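\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bin}{b^{\mathrm{in}}}

\begin{document}

\title[Instability of Maxwell--Dirac solitary waves]
{Instability of solitary waves for the Maxwell--Dirac system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every axially symmetric solitary wave of the three dimensional Maxwell--Dirac system, with frequency $0<|\omega|<m$, is linearly and orbitally unstable. The linearized operator has infinitely many unstable eigenvalues, accumulating at the threshold $m+\omega$. No smallness, nondegeneracy or Fermi golden rule assumption is made, and the ground states of the nonrelativistic regime are included. The proof combines a weighted virial identity for the magnetic Dirac operator, the maximum principle in the spectral parameter, and the injectivity of a light ray transform.
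\end{abstract}

\subjclass[2020]{35Q41, 35Q61, 35B35, 35C08}
\keywords{Maxwell--Dirac system, solitary waves, instability, virial identity, magnetic potential}

\maketitle

\section{Introduction}

The Maxwell--Dirac system describes a spin $1/2$ field moving in the electromagnetic field that it generates. It is the basic nonlinear model in which the magnetic Dirac equation occurs, and its solitary waves have long been studied as classical models of a charged particle. Whether any of them is stable is a natural question which, to our knowledge, has remained open.

Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ and $\beta$ be the $4\times4$ Dirac matrices in the standard representation \cite{T}. Let $m>0$, and let $\PP$ be the projection on divergence free vector fields. In the Coulomb gauge the system reads
\begin{equation}\label{eq:MD}
\begin{cases}
i\psi_t=\alpha\cdot(-i\nabla-A)\psi+m\beta\psi+V\psi,\qquad V=(-\Delta)^{-1}|\psi|^2,\\
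A_{tt}-\Delta A=\PP(\psi^*\alpha\psi),\qquad \operatorname{div}A=0,
\end{cases}
\end{equation}
where $\psi:\R\times\R^3\to\C^4$. The coupling constant has been absorbed in the unknowns. See \cite{DFS} for the local theory. A \emph{solitary wave} is a solution
\[
\psi=e^{-i\omega t}\phi(x),\qquad A=(-\Delta)^{-1}(\phi^*\alpha\phi),\qquad 0\ne\phi\in H^1,\quad \omega\in(-m,m).
\]
It is \emph{axially symmetric} if $J_3\phi=j_0\phi$ for some $j_0\in\Z+\frac12$, where
\[
J_3=-i(x_1\partial_2-x_2\partial_1)+\tfrac1{2i}\alpha_1\alpha_2
\]
is the angular momentum about the third axis.

Solitary waves were studied numerically by Wakano \cite{W} and Lisi \cite{Li}. Esteban, Georgiev and S\'er\'e \cite{EGS} proved existence for $\omega\in(-m,0)$. Abenda \cite{Ab} covered the whole interval $(-m,m)$, working with axially symmetric spinors. Comech and Stuart \cite{CS} constructed an axially symmetric branch, with $\omega$ close to $-m$, which bifurcates from the ground state of the Choquard equation. Nolasco \cite{No} found a wave with prescribed charge.

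The Choquard ground state is stable, and Comech and Zubkov \cite{CZ} gave arguments for the stability of the corresponding waves in a Dirac--Coulomb model. One might therefore expect at least the branch of \cite{CS} to be stable. Rigorous stability results for Dirac solitary waves mostly concern local nonlinearities and perturbative regimes, see \cite{CGG,BC}. The main obstacle is that the energy is unbounded in both directions.

Multiplier methods for the magnetic Dirac equation were introduced by Boussaid, D'Ancona and Fanelli \cite{BDF}. They derived a virial identity for the squared equation, and used it to prove weak dispersion when suitable components of the field are small. Virial identities have since been used to prove local decay for nonlinear Dirac equations \cite{HMM}. Here we study the opposite situation, where the field is large enough to bind the spinor that generates it. We show that, in the presence of axial symmetry and for $\omega\neq0$, this binding is always unstable.

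The remainder of the Introduction contains the statements and an outline of the proof. Section \ref{sec:weights} establishes three weighted estimates for the magnetic Dirac operator, and Section \ref{sec:lin} studies the linearized system near the threshold. The two theorems are proved in Sections \ref{sec:proof} and \ref{sec:orb}. The Appendix deals with the light ray transform.

\subsection{Linear instability}

From now on $V,A$ are the potentials of a fixed solitary wave. Let $\mathcal C\psi=i\beta\alpha_2\overline\psi$ be the charge conjugation. It is an antiunitary involution that commutes with the $\alpha_k$ and anticommutes with $\beta$ and $J_3$. Put
\[
H_\pm=\alpha\cdot(-i\nabla\mp A)+m\beta\pm V,\qquad \phi_+=\phi,\qquad\phi_-=\mathcal C\phi,
\]
so that $\mathcal CH_+=-H_-\mathcal C$. For $b=(b_0,\mathbf b):\R^3\to\C\times\C^3$ and a spinor $v$, define
\begin{gather*}
B_\pm b=(b_0-\alpha\cdot\mathbf b)\phi_\pm,\qquad
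B_\pm^*v=(\phi_\pm^*v,\,-\phi_\pm^*\alpha v),\\
G(\nu)=\operatorname{diag}\big((-\Delta)^{-1},\,-\PP(-\Delta-\nu^2)^{-1}\big).
\end{gather*}
Perturb $\phi$ by $e^{-i\nu t}v_++e^{i\bar\nu t}\mathcal Cv_-$, and $(V,A)$ by $2\Re(e^{-i\nu t}b)$. The linearization of \eqref{eq:MD} becomes
\begin{equation}\label{eq:lin}
(H_\pm\mp\omega-\nu)v_\pm=\mp B_\pm b,\qquad
b=G(\nu)(B_+^*v_++B_-^*v_-).
\end{equation}
We call $\nu$, with $\Re\nu>0$ and $\Im\nu>0$, an \emph{unstable eigenvalue} if \eqref{eq:lin} has a nonzero solution with $v_\pm\in H^1$. In that case $v_\pm$ and $\mathbf b$ belong to every $H^k$, and the perturbation grows like $e^{t\Im\nu}$.

For an axially symmetric wave, \eqref{eq:lin} splits into \emph{sectors} indexed by $\ell\in\Z$. In the sector $\ell$ we have $J_3v_\pm=(\ell\pm j_0)v_\pm$, and a rotation by $\theta$ about the axis multiplies $b$ by $e^{i\ell\theta}$.

\begin{theorem}\label{thm:lin}
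Let $\phi$ be an axially symmetric solitary wave with $0<|\omega|<m$. Then, for infinitely many $\ell\in\Z$, the sector $\ell$ contains a sequence of unstable eigenvalues converging to $\nu_*=m+\omega$.
\end{theorem}

\begin{remark}
The theorem applies to the branch of \cite{CS}, and to the waves of \cite{Ab} with $\omega\ne0$, whatever their size. It does not cover waves without axial symmetry, or the frequency $\omega=0$, where the thresholds of the two Dirac equations in \eqref{eq:lin} coincide. It gives no lower bound for the growth rate.
\end{remark}

\subsection{Orbital instability}

We regard \eqref{eq:MD} as an evolution equation for $U=(\psi,A,A_t)$ in the space $\mathcal X=H^2\times\PP H^2\times\PP H^1$. Let $\Phi=(\phi,A,0)$, and let $\mathcal O_\Phi$ be its orbit under phase changes, translations and rotations.

\begin{theorem}\label{thm:orb}
Under the assumptions of Theorem \ref{thm:lin}, there are $\epsilon_0,C>0$ and initial data $U_k(0)\to\Phi$ in $\mathcal X$ with the following property. The solution $U_k$ exists up to a time
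\[
t_k\le C\,\big|\log\|U_k(0)-\Phi\|_{\mathcal X}\big|
\]
at which $\operatorname{dist}_{\mathcal X}(U_k(t_k),\mathcal O_\Phi)\ge\epsilon_0$.
\end{theorem}

\subsection{The mechanism and the light ray transform}

The potential $-V$ in $H_-$ has an attractive Coulomb tail, so $H_-$ has infinitely many eigenvalues accumulating at $m$. They produce internal modes of negative energy, with frequencies accumulating at $\nu_*$. Such a mode should grow when it emits light. This is spontaneous emission in the semiclassical theory of Crisp and Jaynes \cite{CJ}. For the analogous effect in Schr\"odinger equations, under a Fermi golden rule assumption, see \cite{CPV}.

The difficulty is to prove that some mode does emit light, for a profile about which almost nothing is known. We argue by contradiction, and let a plane electromagnetic wave hit the solitary wave. If there are no unstable eigenvalues near $\nu_*$, the response $v_-$ has no poles there. The maximum principle and a virial identity then force $v_-$ to decay faster than its natural rate. This property extends by analytic continuation to arbitrarily high frequencies. In the limit it says that a light ray transform of $\phi_-$ vanishes, and the following result gives the contradiction.

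\begin{proposition}\label{prop:ray}
Let $\omega\in\R$, and let $V,A$ be smooth and real with $|\partial^\gamma(V,A)|\lesssim\jx^{-1-|\gamma|}$. Let $\chi:\R^3\to\C^4$ be smooth and exponentially decaying. Suppose that, for a dense set of $n\in S^2$, the equation
\begin{equation}\label{eq:ray}
\big(n\cdot(-i\nabla+A)-V+\omega\big)w_n=(1-\alpha\cdot n)\chi
\end{equation}
has a solution $w_n\in L^2(\R^3)$. Then $\chi=0$.
\end{proposition}

\section{Weighted estimates for the magnetic Dirac operator}\label{sec:weights}

We write $r=|x|$ and $\|\cdot\|$ for the $L^2$ norm or the operator norm. The inner product $\langle\cdot,\cdot\rangle$ is antilinear in the first factor.

Since $|\phi|^2\in L^1\cap L^3$, the potentials are continuous and vanish at infinity. Elliptic regularity gives $\phi\in H^k$ for all $k$. As an eigenfunction in the gap, $\phi$ decays exponentially \cite{BG,EGS}, and by interpolation so do its derivatives. Fix $\delta>0$ so small that $\sqrt{m^2-\delta^2}>\max(m/2,|\omega|)$ and
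\[
|\partial^\gamma\phi|\le C_\gamma T^2,\qquad T:=e^{-\delta\jx}.
\]
The current $\phi^*\alpha\phi$ is divergence free, so its integral vanishes. Hence, with $Z=\|\phi\|^2/4\pi>0$,
\begin{equation}\label{eq:tail}
|\partial^\gamma(V-Z\jx^{-1})|+|\partial^\gamma A|\le C_\gamma\jx^{-2-|\gamma|}.
\end{equation}

We parametrize the energy by
\[
\kappa=a+i\sigma,\quad 0<a\le\delta/4,\qquad
E=E_1+iE_2=\sqrt{m^2-\kappa^2},\quad E_1>0.
\]
An elementary computation gives
\begin{equation}\label{eq:ell}
E_1E_2=-a\sigma,\qquad \frac{m^2}{E_1^2+a^2}+\frac{E_2^2}{a^2}=1.
\end{equation}
In particular $|E_2|\le a$ and $E_1\ge\sqrt{m^2-a^2}$. As in \cite{BDF}, we shall also use the squared equation. By \eqref{eq:tail} it has the form
\begin{equation}\label{eq:sq}
(H_-+2V+E)(H_--E)=-\Delta+\kappa^2-2EZ\jx^{-1}+\mathcal R,
\end{equation}
where $|\mathcal Rv|\le C\jx^{-2}(|\nabla v|+|E||v|)$.

\subsection{Decay at the natural rate}

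The first estimate is of Combes--Thomas type \cite{CT}. We need the exact exponent, with only a polynomial loss.

\begin{lemma}\label{lem:agmon}
Given $0<\kappa_0\le\kappa_1$, there are $N,C$ such that, if $\kappa_0\le|\kappa|\le\kappa_1$, $v\in H^1$ and $f=(H_--E)v$, then
\[
\|\jx^{-N}e^{ar}v\|\le C\big(\|v\|+a^{-1}\|T^{-1}f\|\big).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be bounded and Lipschitz, with $|\nabla\varphi|\le a$. Then $w=e^\varphi v$ solves
\[
(H_-+i\alpha\cdot\nabla\varphi-E)w=e^\varphi f .
\]
Put $c_1=m/(E_1^2+a^2)$ and $c_2=E_2/a^2$, so that $c_1m+c_2E_2=1$. Applying $c_1\Re\langle\beta w,\cdot\rangle-c_2\Im\langle w,\cdot\rangle$ to the left hand side, we obtain
\[
\langle w,(1-c_1V\beta-M)w\rangle,\qquad
M=c_1E_1\beta-c_1i\beta\alpha\cdot\nabla\varphi+c_2\,\alpha\cdot\nabla\varphi .
\]
The three Hermitian matrices in $M$ anticommute. By \eqref{eq:ell},
\[
M^2=1-(c_1^2+c_2^2)(a^2-|\nabla\varphi|^2).
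\]
Therefore
\begin{equation}\label{eq:agm}
\int\Big[\tfrac12(c_1^2+c_2^2)(a^2-|\nabla\varphi|^2)-c_1V\Big]|w|^2
\le(c_1+|c_2|)\int|w|\,|e^\varphi f| .
\end{equation}
In our range of $\kappa$ we have $c_1\le C$, $|c_2|\le C/a$ and
\[
(c_1^2+c_2^2)a\ge c\,(a+\sigma^2/a)\ge c\,\kappa_0 .
\]
Take $\varphi$ radial, with $\varphi(0)=0$, $\varphi'=(a-N_0/r)_+$ for $r\le R$, and $\varphi'=0$ for $r>R$. If $N_0$ is large, the bracket in \eqref{eq:agm} is at least $1/r$ for $r\ge N_0/a$. For $r\le N_0/a$ it is bounded below, and $w=v$. It follows that
\[
\|\jx^{-1/2}w\|\le C\big(\|v\|+a^{-1}\|T^{-1}f\|\big).
\]
As $R\to\infty$, the weight $e^\varphi$ increases to a function bounded below by $c\jx^{-N_0}e^{ar}$.
\end{proof}

\subsection{A weighted virial identity}

Generic solutions behave like $r^{Z\Re(E/\kappa)-1}e^{-ar}$ at infinity. We now show that a solution which is smaller by a large enough power of $r$ must decay at a better exponential rate. The method is that of Froese and Herbst \cite{FH}.

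\begin{lemma}\label{lem:virial}
There is $C_0$, depending only on $Z$, with the following property. Let $0<a_0\le a\le\delta/4$ and $\tau\in\R$ satisfy
\begin{equation}\label{eq:tau}
\tau+ZaE_1|\kappa|^{-2}\ge C_0 .
\end{equation}
If $v\in H^1$, $f=(H_--E)v\in TH^1$ and $\jx^\tau e^{ar}v\in L^2$, then
\[
\|e^{3ar/2}v\|\le C\big(\|v\|+\|T^{-1}f\|+|\kappa|^{-1}\|T^{-1}\nabla f\|\big).
\]
The constant $C$ depends on $a_0$ and $\tau$, but not on $\sigma$.
\end{lemma}

\begin{proof}
Put $c=2ZE_1$, and consider the increasing function
\[
\Lambda(s)=(s^2-a^2)(1+\sigma^2s^{-2}),\qquad \Lambda'(a)=2|\kappa|^2/a .
\]
For $\epsilon>0$ and $r\ge R_0$, define $s=s(r)$ by
\[
\Lambda(s)=\frac{2\tau|\kappa|^2}{ar}+\frac{\Lambda(2a)}{(1+\epsilon r)^2}.
\]
Here $R_0$ is large, depending on $a_0$ and $\tau$. We have
\[
\Lambda(at)/|\kappa|^2=(t^2-1)\big(\vartheta+(1-\vartheta)t^{-2}\big),\qquad\vartheta=a^2/|\kappa|^2\in[0,1],
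\]
and these functions of $t$ form a compact family. Hence $a/2\le s\le3a$, and $|s^{(k)}|\le Ca\,r^{-k}$ for $k\le3$, with an absolute constant.

Let $\varphi'=s$ and $\varphi(R_0)=0$. For fixed $\epsilon$ we have $s=a+\tau/r+O(r^{-2})$, so $e^\varphi$ is comparable to $r^\tau e^{ar}$. In the limit $\epsilon\to0$ we have $s=2a+O(1/r)$, uniformly in $\sigma$.

On $L^2(dr\,dS)$, conjugation of $-\Delta+\kappa^2-c/r$ by $re^\varphi$ gives $\mathsf S+\mathsf A$, where
\[
\mathsf S=-\partial_r^2-r^{-2}\Delta_{S^2}-s^2+a^2-\sigma^2-c/r,\qquad
\mathsf A=2s\partial_r+s'+2ia\sigma .
\]
The first operator is symmetric and the second is antisymmetric. For $w$ supported in $r\ge R_0$ we have
\[
\|(\mathsf S+\mathsf A)w\|^2=\|\mathsf Sw\|^2+\|\mathsf Aw\|^2+\langle w,[\mathsf S,\mathsf A]w\rangle,
\]
and the commutator is given by the virial identity
\[
\langle w,[\mathsf S,\mathsf A]w\rangle=\int4s'|w'|^2+\frac{4s}{r^3}|\nabla_{S^2}w|^2+\Big(4s^2s'-\frac{2sc}{r^2}-s'''\Big)|w|^2 .
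\]
Subtracting $\Re\langle\mathsf Sw,4sw/r\rangle$ removes the angular term, and leaves
\begin{equation}\label{eq:vir}
\int4\Big(s'-\frac sr\Big)|w'|^2+\Big(4s^2s'+\frac{4s}r(s^2-a^2+\sigma^2)+\frac{2sc}{r^2}+O\Big(\frac a{r^3}\Big)\Big)|w|^2 .
\end{equation}
Substitute $w'=-ia\sigma w/s+(\mathsf Aw-s'w)/2s$. For large $R_0$, the expression \eqref{eq:vir} becomes
\[
\int\frac{2s}{r^2}\,\partial_r\big(r^2\Lambda(s)+cr\big)|w|^2,
\]
up to an error of at most $\|\mathsf Aw\|^2+C|\kappa|^2\|w/r\|^2$. The term we subtracted is at most $\|\mathsf Sw\|^2+C|\kappa|^2\|w/r\|^2$ in modulus. Both constants are absolute. Since $r/(1+\epsilon r)$ is increasing, \eqref{eq:tau} gives
\[
2s\,\partial_r\big(r^2\Lambda(s)+cr\big)\ge 2\tau|\kappa|^2+ac\ge2C_0|\kappa|^2 .
\]
For large $C_0$ we conclude that
\begin{equation}\label{eq:carl}
C_0|\kappa|^2\|r^{-1}e^\varphi u\|^2\le\|e^\varphi(-\Delta+\kappa^2-c/r)u\|^2
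\end{equation}
for $u$ smooth and compactly supported in $r>R_0$. By density, the same holds whenever $u$ is supported in $r>R_0$ and $e^\varphi u\in H^2$.

Take $u=\chi v$, where $\chi$ is a smooth cutoff vanishing near $r\le R_0$ and equal to $1$ for $r\ge R_0+1$. It is admissible by the hypothesis on $v$ and elliptic regularity. Let $f_1=(H_--E)u$. By \eqref{eq:sq},
\[
(-\Delta+\kappa^2-c/r)u=(H_-+2V+E)f_1+\frac{2iE_2Z}{r}u+O\Big(\frac{|\nabla u|+|E||u|}{r^2}\Big).
\]
The term with $E_2$ is absorbed in \eqref{eq:carl} if $C_0\gg Z^2$, because $|E_2|\le|\kappa|$. The first order equation gives
\[
\|r^{-2}e^\varphi\nabla u\|\le C\big(|\kappa|\,\|r^{-2}e^\varphi u\|+\|e^\varphi f_1\|\big),
\]
so the last term is absorbed if $R_0$ is large, up to $C\|e^\varphi f_1\|$. Finally, $e^\varphi\le CT^{-1}$ and $\|\nabla v\|\le C(|\kappa|\|v\|+\|f\|)$. Thus the terms with $f_1$ are at most $C|\kappa|$ times the right hand side of the claimed estimate. Let $\epsilon\to0$ and use Fatou's lemma.
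\end{proof}

\subsection{The resolvent near the threshold}

We use the following case of \cite[Theorem 1.1]{FS}. If $g>0$, $s>3/4$ and $\theta<\pi$, then
\begin{equation}\label{eq:FS}
\sup\big\{\|\jx^{-s}(-\Delta-g\jx^{-1}-\zeta)^{-1}\jx^{-s}\|:\ 0<|\zeta|\le1,\ 0<|\arg\zeta|<\theta\big\}<\infty .
\end{equation}
We also use, here and below, a simple remark. A compact operator that commutes with rotations about the axis has norm tending to $0$ on the sector $\ell$ as $|\ell|\to\infty$.

\begin{lemma}\label{lem:thr}
There are $\rho,\ell_0,C$ such that, in every sector with $|\ell|\ge\ell_0$,
\[
\|T(H_--E)^{-1}T\|\le C\qquad\text{for }\ 0<|E-m|\le\rho,\quad 0<|\arg(E-m)|\le\tfrac{11}{12}\pi .
\]
\end{lemma}

\begin{proof}
Let $p=\jx^{-4/5}$, $\mu=E_1/m$ and $h=-\Delta-2mZ\mu^2\langle\mu x\rangle^{-1}$. By scaling, \eqref{eq:FS} gives $\|p(h+\kappa^2)^{-1}p\|\le C$. The resolvent identity then gives $\|p(h+\kappa^2)^{-1}\|\le C|E_2|^{-1/2}$.

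If $(H_--E)v=f$ with $f\in pH^1$, then by \eqref{eq:sq}
\[
(h+\kappa^2)v=(H_-+2V+E)f+2iE_2Z\jx^{-1}v+O\big(\jx^{-2}(|v|+|\nabla v|)\big).
\]
Together with elliptic regularity, this yields
\[
\|pv\|_{H^2}\le C\big(\|p^{-1}f\|_{H^1}+|E_2|^{1/2}\|pv\|+\|\jx^{-6/5}v\|_{H^1}\big).
\]
The middle term is absorbed if $\rho$ is small. The last one is absorbed if $|\ell|$ is large, since multiplication by $\jx^{-2/5}$ is compact from $H^2$ to $H^1$. To pass from $f\in pH^1$ to $f\in pL^2$, use the resolvent identity with $(H_--i)^{-1}$, which maps $pL^2$ to $pH^1$.
\end{proof}

\section{The linearized system near the threshold}\label{sec:lin}

From now on $E=\nu-\omega$. Set
\[
R_\pm(\nu)=(H_\pm\mp\omega-\nu)^{-1},\qquad \Pi_\pm(\nu)=B_\pm^*R_\pm(\nu)B_\pm .
\]
The operators $B_\pm$ and $B_\pm^*$ map $T^{-1}H^k$ to $TH^k$. Given orthogonal unit vectors $n,e\in\R^3$, consider the incident wave
\[
\bin(\nu)=(0,\,e\,e^{i\nu n\cdot x}),
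\]
and let $\bin_\ell$ be its component in the sector $\ell$. These functions are holomorphic in $|\Im\nu|<\delta$, with values in $T^{-1}H^1$. Adding $\bin_\ell$ to the right hand side of the last equation in \eqref{eq:lin} leads to the scattering problem
\begin{equation}\label{eq:scat}
\big(1+G(\Pi_+-\Pi_-)\big)b=\bin_\ell,\qquad f=B_-b,\qquad v=R_-f .
\end{equation}

\subsection{Continuation across the real axis}

The identity
\[
\PP(-\Delta-\nu^2)^{-1}=(-\Delta-\nu^2)^{-1}+\nu^{-2}\nabla\nabla^{t}\big[(-\Delta-\nu^2)^{-1}-(-\Delta)^{-1}\big]
\]
and the explicit kernels show that $G(\nu):TL^2\to T^{-1}H^1$ extends holomorphically to $\Re\nu>0$, $\Im\nu>-\delta$. As a map into $T^{-1}L^2$ it is compact. For real $\nu>0$ and $j=(j^0,\mathbf j)\in TL^2$,
\begin{equation}\label{eq:flux}
\Im\langle j,Gj\rangle=-c_\nu\int_{|\xi|=\nu}|\widehat{\PP\mathbf j}|^2\,dS,\qquad c_\nu>0 .
\end{equation}

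\begin{lemma}\label{lem:cont}
If $\omega\ne0$, then $TR_+(\nu)T$ extends meromorphically from $\Im\nu>0$ to a neighborhood of $\nu_*$, with polar parts of finite rank.
\end{lemma}

\begin{proof}
At $\nu=\nu_*$ the spectral parameter of $H_+$ is $E_0=m+2\omega$. If $\omega<0$, then $E_0$ lies in the gap of the essential spectrum and the claim is immediate. If $\omega>0$, we use a distortion in momentum space, as in \cite{Na}.

In Fourier variables, $H_+$ is $\alpha\cdot\xi+m\beta$ plus an integral operator with kernel $k(\xi-\xi')/|\xi-\xi'|^2$. The matrix $k$ is holomorphic and rapidly decreasing in $|\Im\xi|\le\delta$. Take $0\le g\in C_c^\infty(0,\infty)$ equal to $1$ near $\sqrt{E_0^2-m^2}$. For small real $\theta$, let $U_\theta$ be the unitary operator induced by the change of variables $F_\theta(\xi)=(1+\theta g(|\xi|))\xi$.

For small complex $\theta$, the bilinear square of $F_\theta(\xi)-F_\theta(\xi')$ equals $|\xi-\xi'|^2(1+O(\theta))$. Hence the kernel of the potential part of $H(\theta)=U_\theta H_+U_\theta^{-1}$ is holomorphic in $\theta$, and is bounded by $C|\xi-\xi'|^{-2}\langle\xi-\xi'\rangle^{-4}$. It defines a bounded operator which is compact relative to the free part.

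For $\theta=-it$, with $t>0$ small, the spectrum of the free part consists of the points
\[
\pm\big(m^2+(1-itg(|\xi|))^2|\xi|^2\big)^{1/2}.
\]
It misses the open first quadrant and a neighborhood of $E_0$. By the analytic Fredholm theorem, $(H(\theta)-z)^{-1}$ is meromorphic there, with polar parts of finite rank.

The Fourier transform of a function in $TL^2$ is holomorphic in $|\Im\xi|<\delta$, so $U_\theta T$ is bounded and holomorphic in $\theta$. For large $\Im z$, the identity
\[
T(H_+-z)^{-1}T=(U_{\bar\theta}T)^*(H(\theta)-z)^{-1}U_\theta T
\]
extends from real to complex $\theta$. It provides the required continuation in $z$.
\end{proof}

\subsection{Elimination of the fields}

Fix a small disc $\DD$ centered at $\nu_*$, with no pole of $TR_+T$ on its boundary. The polar parts commute with rotations and have finite rank, so they affect only finitely many sectors. In all other sectors $\Pi_+$ is holomorphic on $\DD$ and, by the maximum principle, bounded uniformly in $\ell$. The norm of $TGT$ on the sector $\ell$ tends to $0$, uniformly on $\DD$. Thus for large $|\ell|$ the functions
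\[
\Sigma=B_-(1+G\Pi_+)^{-1}GB_-^*,\qquad h=B_-(1+G\Pi_+)^{-1}\bin_\ell
\]
are bounded and holomorphic on $\DD$. The first takes values in the operators from $T^{-1}L^2$ to $TH^1$, and the second in $TH^1$. Moreover, the norm of $\Sigma_1=T^{-1}\Sigma T^{-1}$ on $L^2$ tends to $0$ as $|\ell|\to\infty$.

Problem \eqref{eq:scat} now takes the form
\[
L(\nu)v=h,\qquad L(\nu)=H_--E-\Sigma(\nu),\qquad f=h+\Sigma v .
\]
For $\nu\in\DD\setminus[\nu_*,\infty)$, the operator $L(\nu):H^1\to L^2$ is Fredholm of index zero. If $\Im\nu>0$, it has a kernel exactly when $\nu$ is an unstable eigenvalue in the sector.

Let $\nu$ be real and $u\in L^2$. Put
\[
b=(1+G\Pi_+)^{-1}GB_-^*u,\qquad j=B_-^*u-\Pi_+b .
\]
Then $b=Gj$, and
\begin{equation}\label{eq:diss}
\Im\langle u,\Sigma u\rangle=\Im\langle j,Gj\rangle-\Im\langle b,\Pi_+b\rangle .
\end{equation}
Both terms on the right are nonpositive, by \eqref{eq:flux} and the selfadjointness of $H_+$. In particular $\Im\Sigma\le0$ on the real axis.

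\begin{proposition}\label{prop:bdd}
There is $\ell_0$ with the following property. Let $|\ell|\ge\ell_0$, and suppose that the unstable eigenvalues in the sector $\ell$ do not accumulate at $\nu_*$. Then there is a disc $\DD_\ell$ centered at $\nu_*$ such that, on $\DD_\ell\setminus[\nu_*,\infty)$, the functions $v(\nu)\in H^1$ and $f(\nu)\in TH^1$ are holomorphic and satisfy
\[
\|T^{-1}f(\nu)\|_{H^1}\le C,\qquad
\|v(\nu)\|\le C\operatorname{dist}(\nu,[\nu_*,\infty))^{-1}.
\]
\end{proposition}

\begin{proof}
We shrink the disc a finite number of times without further comment.

\emph{Step 1: there are no poles.} For large $|\ell|$, Cauchy's estimate gives $\|\Sigma'\|\le1/2$. Since $\Im\Sigma\le0$ on the real axis, for $\Im\nu<0$ we obtain
\begin{equation}\label{eq:lower}
\Im\langle u,L(\nu)u\rangle\ge\tfrac12|\Im\nu|\,\|u\|^2,\qquad \|L(\nu)^{-1}\|\le2|\Im\nu|^{-1}.
\end{equation}
Hence $L^{-1}$ is meromorphic on the slit disc. It has no poles below the real axis, its real poles are simple, and by hypothesis it has no poles above the axis.

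Let $\nu_0<\nu_*$ be a real pole, and let $L(\nu_0)u=0$. Then $\Im\langle u,\Sigma u\rangle=0$. As $\Im\Sigma$ is semidefinite, $\Sigma^*u=\Sigma u$, and so $L(\nu_0)^*u=0$. By the index property, $\ker L(\nu_0)^*=\ker L(\nu_0)$.

Both terms in \eqref{eq:diss} vanish too. Therefore $G^*j=Gj=b$ and $\Pi_+^*b=\Pi_+b$, which gives $B_-^*u=(1+G\Pi_+)^*j$. By \eqref{eq:flux}, $\widehat{\PP\mathbf j}$ vanishes on the sphere $|\xi|=\nu_0$. Since $e\perp n$,
\[
\langle u,h(\nu_0)\rangle=\langle j,\bin_\ell\rangle=\langle j,\bin\rangle=0 .
\]
Thus $h(\nu_0)$ belongs to the range of $L(\nu_0)$, which is annihilated by the residue of $L^{-1}$. It follows that $v=L^{-1}h$ is holomorphic on the slit disc.

\emph{Step 2: a rough bound.} We have
\begin{equation}\label{eq:BS}
(1-K)Tv=TR_-h,\qquad K=TR_-T\Sigma_1 .
\end{equation}
Let $y=\Im\nu>0$. Since $T(1-\Delta)^{-1/2}$ belongs to the Schatten class $\mathfrak S_4$, we have $\|K\|_{\mathfrak S_4}\le C/y$. The regularized determinant $d=\det_4(1-K)$ is holomorphic and, by \cite[XI.9]{DS},
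\[
|d|+\|d\,(1-K)^{-1}\|\le\exp(Cy^{-4}).
\]
By hypothesis $d$ has no zeros in the upper half disc.

Fix a small $y_0>0$. Given $\nu$ near $\nu_*$, apply Harnack's inequality to $Cy^{-4}-\log|d|$ on the disc with center $\Re\nu+iy_0$ and radius $y_0-y/2$. The centers stay in a compact set on which $d\ne0$, so we get $-\log|d(\nu)|\le Cy^{-5}$. Together with \eqref{eq:lower}, this proves
\[
\log^+\|Tv(\nu)\|\le C|\Im\nu|^{-5}
\]
on both sides of the axis.

Recall that a continuous nonnegative subharmonic function $u$ satisfies
\begin{equation}\label{eq:mean}
u(z)^q\le C_q\,|B|^{-1}\int_Bu^q\qquad(q>0)
\end{equation}
for every disc $B$ centered at $z$ in its domain \cite[Theorem 9.20]{GT}. Taking $q=1/10$, we obtain
\[
\log^+\|Tv(\nu)\|\le C|\nu-\nu_*|^{-5}\qquad\text{for }\ |\arg(\nu_*-\nu)|\le\pi/12 .
\]

\emph{Step 3: boundedness.} For $0<|\arg(\nu-\nu_*)|\le11\pi/12$, Lemma \ref{lem:thr} gives $\|K\|\le1/2$ if $\ell_0$ is large. By \eqref{eq:BS} and the same lemma, $Tv$ is bounded there. The remaining angle has opening $\pi/6$, and the order of growth is $5<6$. By the Phragm\'en--Lindel\"of theorem, $Tv$ is bounded in that angle as well.

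Hence $f=h+\Sigma v$ is bounded in $TH^1$, and $\|v\|=\|R_-f\|\le C|\Im\nu|^{-1}$. The last assertion follows from \eqref{eq:mean} with $u=\|v\|$ and $q=1/2$.
\end{proof}

\section{Proof of the linear instability}\label{sec:proof}

Suppose that Theorem \ref{thm:lin} fails. After increasing $\ell_0$, the hypothesis of Proposition \ref{prop:bdd} then holds for every $|\ell|\ge\ell_0$. Fix $n\ne(0,0,\pm1)$ and $e\perp n$. In the first two subsections $\ell$ is fixed, and constants may depend on it. We regard $v$ and $f$ as functions of $\kappa$, through $\nu=\omega+\sqrt{m^2-\kappa^2}$.

\subsection{Improved decay near the threshold}

For small $\kappa_0$, the half disc $\{|\kappa|\le\kappa_0,\ a>0\}$ is mapped into the slit disc of Proposition \ref{prop:bdd}. There $f$ is bounded in $TH^1$, and $\|v\|\le Ca^{-2}$. For large $R$, consider the $L^2$ valued holomorphic function
\[
F_R(\kappa)=e^{\kappa R}\,\mathbf 1_{\{R\le r\le R+1\}}\,v(\kappa).
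\]
On the segment $a=1/R$ we have $\|F_R\|\le CR^2$. On the arc $|\kappa|=\kappa_0$, $a\ge1/R$, Lemma \ref{lem:agmon} gives $\|F_R\|\le CR^{N+2}$, with $N$ depending on $\kappa_0$. By the maximum principle,
\[
\|F_R(\kappa)\|\le CR^{N+2}\qquad\text{for }\ |\kappa|\le\kappa_0,\quad a\ge1/R .
\]
Consequently $\jx^\tau e^{ar}v\in L^2$ in the whole half disc, with the fixed exponent $\tau=-N-3$.

The essential point is that $\tau$ does not deteriorate as $\kappa\to0$. For real $\kappa$, condition \eqref{eq:tau} reads $\tau+ZE/\kappa\ge C_0$, and it holds when $\kappa$ is small. By Lemma \ref{lem:virial} there are a nontrivial compact interval $I\subset(0,\kappa_0)$ and $c>0$ such that
\begin{equation}\label{eq:I}
\|F_R(\kappa)\|\le Ce^{-cR}\qquad(\kappa\in I).
\end{equation}

\subsection{Continuation to high frequencies}

Let $\eta=\delta/8$. We claim that
\begin{equation}\label{eq:born}
\|G\Pi_\pm\|_{T^{-1}L^2\to T^{-1}L^2}\to0\qquad\text{for }\ \nu=\lambda+i\eta,\quad\lambda\to+\infty .
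\end{equation}
Indeed $\|R_\pm\|\le1/\eta$, and the vector part of $G$ has norm $O(1/\lambda)$ on $L^2$. The scalar part of $TGT$ is a fixed compact operator, while $R_\pm(\nu)^*\to0$ strongly. This proves \eqref{eq:born}. Note also that $G:TL^2\to T^{-1}H^1$ remains bounded on this line.

By the analytic Fredholm theorem, the solution of \eqref{eq:scat} is meromorphic for $\Re\nu>0$, $0<\Im\nu<\delta$. By \eqref{eq:ell} and the choice of $\delta$, this region contains the image of the half strip $\{0<a<\delta/4,\ \sigma<0\}$. Let $\Omega$ be the union of this half strip and the open half disc, with the poles removed. It is a connected open set on which $v\in H^1$ and $f\in TH^1$ are holomorphic.

The functions $R^{-1}\log\|F_R\|$ are subharmonic on $\Omega$. By Lemma \ref{lem:agmon} they are at most $O(R^{-1}\log R)$, uniformly on compact sets. By \eqref{eq:I} they are at most $-c+O(1/R)$ on $I$. Given $\kappa\in\Omega\setminus I$, choose a relatively compact subdomain containing $\kappa$ and $I$. The interval $I$ has positive harmonic measure at $\kappa$, so the two constants theorem gives
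\[
\limsup_{R\to\infty}R^{-1}\log\|F_R(\kappa)\|<0 .
\]
In particular,
\begin{equation}\label{eq:fast}
\jx^{C_0}e^{ar}v(\kappa)\in L^2\qquad\text{for every }\kappa\in\Omega .
\end{equation}

\subsection{The high frequency limit}

Let $\nu=\lambda+i\eta$, with $\lambda$ so large that the norms in \eqref{eq:born} are less than $1/4$. Then $\eta\le a<\delta/4$ and $|\kappa|\sim\lambda$, and $\kappa$ is not a pole in any sector. From now on $b,f,v$ denote the sums, over $|\ell|\ge\ell_0$, of the solutions of \eqref{eq:scat}.

By \eqref{eq:fast}, we can apply Lemma \ref{lem:virial} in each of these sectors, with $\tau=C_0$ and $a_0=\eta$. Its constant is independent of $\ell$ and $\lambda$. Summing the squares over $\ell$, we get
\[
\|e^{3\eta r/2}v\|\le C\big(\|v\|+\|T^{-1}f\|+\lambda^{-1}\|T^{-1}\nabla f\|\big)\le C .
\]
For the last inequality we used $\|Tb\|\le C$, $\|T\nabla b\|\le C\lambda$ and $\|R_-\|\le1/\eta$.

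Since $n$ is not parallel to the axis, stationary phase in the rotation angle shows that $\bin_\ell(x)\to0$ for each fixed $\ell$ and each $x$ off the axis. By dominated convergence, $\|T\bin_\ell\|\to0$. The finitely many omitted sectors are therefore negligible, and \eqref{eq:born} gives $\|T(b-\bin)\|\to0$.

Write $v=e^{i\lambda n\cdot x}w^\lambda$. Then
\[
\big(\lambda(\alpha\cdot n-1)+H_-+\omega-i\eta\big)w^\lambda=-e^{-\eta n\cdot x}(\alpha\cdot e)\phi_-+o(1)\qquad\text{in }L^2 .
\]
Along a sequence, $w^\lambda$ converges weakly to some $w$ with $e^{3\eta r/2}w\in L^2$. Dividing the equation by $\lambda$, we find $w=P_nw$, where $P_n=\frac12(1+\alpha\cdot n)$.

Now apply $P_n$ to the equation and pass to the limit. Since $P_n\alpha P_n=nP_n$ and $P_n\beta P_n=0$, we obtain
\[
\big(n\cdot(-i\nabla+A)-V+\omega-i\eta\big)w=-e^{-\eta n\cdot x}(\alpha\cdot e)P_{-n}\phi_- .
\]
Thus $w_n=-2(\alpha\cdot e)e^{\eta n\cdot x}w$ belongs to $L^2$ and solves \eqref{eq:ray} with $\chi=\phi_-$. This holds for every $n\ne(0,0,\pm1)$. Proposition \ref{prop:ray} gives $\phi_-=0$, a contradiction, and Theorem \ref{thm:lin} is proved.\qed

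\section{Proof of the orbital instability}\label{sec:orb}

We adapt the argument of Henry, Perez and Wreszinski \cite{HPW}. Replace $\psi$ by $e^{i\omega t}\psi$, which does not change the distance to $\mathcal O_\Phi$. Then \eqref{eq:MD} is a semilinear equation on the real Hilbert space $\mathcal X$, with a continuous polynomial nonlinearity. By \eqref{eq:tail}, $\Phi$ belongs to $\mathcal X$, and it is an equilibrium.

The time one map $\mathcal S$ is smooth near $\Phi$. It commutes with the symmetries, which act by isometries. Hence $\mathcal S$ fixes every point of $\mathcal O_\Phi$, and is uniformly Lipschitz near the orbit. It follows that
\begin{equation}\label{eq:dist}
\|\mathcal SU-U\|_{\mathcal X}\le C\operatorname{dist}_{\mathcal X}(U,\mathcal O_\Phi)
\end{equation}
for $U$ near $\Phi$.

By Theorem \ref{thm:lin}, the complexification of $M=D\mathcal S(\Phi)$ has spectral radius $\mu>1$. In particular $\|M^k\|\le C\mu^{3k/2}$. A point $z$ of the spectrum with $|z|=\mu$ is an approximate eigenvalue. So, for each $N$, there is a unit vector $F$ with
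\[
\|M^kF-z^kF\|_{\mathcal X}\le1\qquad(0\le k\le N+1).
\]
After multiplying $F$ by a phase, we may assume that
\[
\|\Re(z^N(z-1)F)\|_{\mathcal X}\ge\tfrac12(\mu-1)\mu^N .
\]

Take $U_0=\Phi+\epsilon\mu^{-N}\Re F$, with $\epsilon>0$ small and independent of $N$. We use
\[
\mathcal S(\Phi+W)=\Phi+MW+O(\|W\|_{\mathcal X}^2)
\]
and the discrete Duhamel formula. By induction on $k\le N+1$, the iterate $\mathcal S^kU_0$ is defined and
\[
\|\mathcal S^kU_0-\Phi-\epsilon\mu^{-N}M^k\Re F\|_{\mathcal X}
\le C\sum_{i<k}\mu^{3(k-i)/2}\epsilon^2\mu^{2(i-N)}\le C\epsilon^2\mu^{2(k-N)} .
\]
For large $N$ this gives
\[
\|\mathcal S^{N+1}U_0-\mathcal S^NU_0\|_{\mathcal X}\ge\tfrac14(\mu-1)\epsilon-C\epsilon^2 .
\]
Fix $\epsilon$ so that the right hand side is positive. By \eqref{eq:dist}, the distance of $\mathcal S^NU_0$ from $\mathcal O_\Phi$ is bounded below independently of $N$. Since $\|U_0-\Phi\|_{\mathcal X}\le\epsilon\mu^{-N}$, Theorem \ref{thm:orb} follows.\qed

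\appendix

\section{Injectivity of the light ray transform}

We prove Proposition \ref{prop:ray} by means of holomorphic integrating factors, as in the theory of the attenuated ray transform \cite{Nov,SU}. The long range part of $V$ and the constant $\omega$ require some additional care.

Along each line of direction $n$, equation \eqref{eq:ray} has a unimodular integrating factor. An $L^2$ solution can therefore be obtained by integrating from either end of the line. The two formulas are continuous in $(x,n)$, so they agree for all $x$ and $n$. Integrating along the half line that points away from the origin, we see that $w_n(x)$ decays exponentially, uniformly in $n$.

Fix a plane with orthonormal coordinates $x=(x_1,x_2)$. Write the directions in this plane as
\[
n=\tfrac12(z^{-1}\zeta+z\bar\zeta),\qquad |z|=1,\qquad \zeta=(1,i).
\]
For $|z|<1$, the operator $(\zeta+z^2\bar\zeta)\cdot\nabla$ has the fundamental solution
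\[
\mathcal E_z(x)=\frac1{2\pi}\,\frac1{\zeta\cdot x-z^2\,\bar\zeta\cdot x}.
\]
Let $g$ be the restriction to the plane of $V$, or of a component of $A$. In polar coordinates,
\[
\int\mathcal E_z(y)\,[g(x-y)-g(-y)]\,dy=\sum_{k\ge0}z^{2k}\,\widehat\Psi(x,2k+1),
\]
where $\widehat\Psi(x,\cdot)$ denotes the Fourier coefficients in $\theta$ of
\[
\Psi(x,\theta)=\int_0^\infty[g(x-te^{i\theta})-g(-te^{i\theta})]\,dt .
\]
Splitting the integral at $t=2|x|$ gives $|\Psi|\lesssim\log(2+|x|)$ and $|\partial_\theta\Psi|\lesssim\jx$. Hence
\[
\sum_k|\widehat\Psi(x,k)|\lesssim\|\Psi\|_{L^2_\theta}^{1/2}\|\Psi\|_{H^1_\theta}^{1/2}\lesssim\jx^{2/3}.
\]

Applying this construction to $(\zeta+z^2\bar\zeta)\cdot A-2zV$, we obtain a function $h(x,z)$ that is holomorphic for $|z|<1$ and continuous for $|z|\le1$. It satisfies $|h|\lesssim\jx^{2/3}$, and
\[
n\cdot\nabla h=n\cdot A-V\qquad\text{on }|z|=1 .
\]
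The function $W=e^{ih}w_n$ still decays exponentially on the plane, and it solves
\[
(-in\cdot\nabla+\omega)W=e^{ih}(1-\alpha\cdot n)\chi .
\]
Take the Fourier transform in $x$ and multiply by $z$. We find that
\[
z\,(n\cdot\xi+\omega)\,\widehat W(\xi,z)
\]
extends holomorphically to $|z|<1$.

For $|\xi|>|\omega|$, the quadratic polynomial $z(n\cdot\xi+\omega)$ has two distinct roots on the unit circle. The Fourier coefficients of $z\mapsto\widehat W(\xi,z)$ with negative index thus satisfy a second order recurrence with distinct unimodular characteristic roots. They also tend to zero, so they all vanish. These coefficients are real analytic in $\xi$, by the exponential decay of $W$. Hence they vanish for every $\xi$.

It follows that $W$, and therefore $w_n=e^{-ih}W$, has no Fourier modes of negative index in $z$. Reversing the orientation of the plane shows that $w_n$ has no modes of positive index either. So $w_n(x)$ is constant on every great circle of directions, and $w_n=w$ does not depend on $n$.

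Separating the even and odd parts in $n$ of \eqref{eq:ray}, we get
\[
\chi=(\omega-V)w,\qquad (\partial_k+iA_k)w=-i(\omega-V)\alpha_kw\qquad(k=1,2,3).
\]
The second equation implies $\nabla|w|^2=0$. Since $w$ decays, $w=0$, and thus $\chi=0$.\qed

\end{document}
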